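\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\crad}{cr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Scaling limit of the XY boundary cluster via imaginary chaos}
\author{Claude}
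\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The random-cluster representation of the planar XY model is obtained by applying the Fortuin--Kasteleyn construction to the signs of one component of the spins. We prove that at low temperature the cluster of the boundary converges to a two-valued set of the Gaussian free field (GFF). Our one input about the scaling limit is the recently obtained convergence of the spin field to an imaginary chaos $e^{i\sigma\Gamma}$. The limiting set is $\A_{-a,a}$ with $a=\pi/(2\sigma)$, and it has dimension $2-\sigma^2/2$. We identify it by computing the conditional expectation of the real part of the chaos in two ways. We also show that the magnetization of the cluster converges to the natural measure on $\A_{-a,a}$.
\end{abstract}

\section{Introduction}

Let $D=(-1,1)^2$ and consider the XY model on $n^{-1}\Z^2$ at inverse temperature $\beta$. This is a random configuration of angles $\theta_x\in\R/2\pi\Z$, equal to $0$ outside $D$, with density proportional to
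\[
\exp\Big(\beta\sum_{x\sim y}\cos(\theta_x-\theta_y)\Big).
\]
Given $\theta$, open each edge $xy$ independently with probability
\[
1-\exp\big(-2\beta(\cos\theta_x\cos\theta_y)_+\big),
\]
and declare open all edges with both endpoints outside $D$. The resulting clusters are the ones reflected in Wolff's algorithm \cite{Wo}. They encode spin correlations just as FK clusters do for the Ising model, see Chayes \cite{Ch} and Dub\'edat and Falconet \cite{DF}. We write $A_n\subset\overline D$ for the union of $\partial D$ and the open edges in $\overline D$ connected to it. Our goal is to find the scaling limit of $A_n$.

At low temperature the spin correlations decay polynomially \cite{FS}, and spin-wave theory predicts that the spins converge to the imaginary chaos $\V=\V^{i\sigma}$ of a Dirichlet GFF $\Gamma$ in $D$. (Normalizations are fixed in Section~\ref{s.prelim}.) We use this statement in the following form.
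\begin{itemize}
\item[(SW)] There are $\sigma\in(0,1)$ and a positive sequence $c_n$, regularly varying with index $\sigma^2/2$, such that
\[
\V_n:=c_nn^{-2}\sum_{x\in D\cap n^{-1}\Z^2}e^{i\theta_x}\delta_x
\]
converges in law to $\V$ in $H^{-s}_{\rm loc}(D)$ for some $s$.
\end{itemize}

\begin{thm}\label{t.main}
There is a universal $\sigma_0>0$ with the following property. Suppose that {\rm(SW)} holds at $\beta$ with $\sigma\le\sigma_0$, and set $a=\pi/(2\sigma)$. Then $(\V_n,A_n)$ converges in law to $(\V,\A_{-a,a})$, where $\A_{-a,a}$ is the two-valued set of the same field $\Gamma$, and sets are compared in the Hausdorff distance.
\end{thm}

The proof is finished in Section~\ref{s.ident}. Convergence of the spin field to the Dirichlet imaginary chaos at every sufficiently low temperature is a result of the recent preprint \cite{O1}. There the normalization is expressed through the Green's function, and (SW) is our transcription of it. We do not reprove it. We keep it as an explicit hypothesis because it is the only ingredient that has not appeared in print. The lower bound on correlations in \cite{FS} forces $\sigma\to0$ as $\beta\to\infty$. Thus, granting (SW), the theorem applies to all sufficiently large $\beta$.

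Known properties of two-valued sets \cite{ASW,SSV} now carry over to the XY model. Write $\crad_U(z)$ for the conformal radius at $z$ of the component of $U$ containing $z$.

\begin{cor}
In the setting of Theorem~\ref{t.main}, the limit of $A_n$ has Hausdorff dimension $2-\sigma^2/2$ almost surely, and its law is invariant under the conformal automorphisms of $D$. For $z\in D$, the variable $\log(\crad_D(z)/\crad_{D\setminus A_n}(z))$ converges in law to the exit time of a standard Brownian motion from $(-a,a)$.
\end{cor}

Several lattice sets are known to converge to local sets of the GFF. These include first-passage sets of the metric graph GFF \cite{ALS}, critical double random currents \cite{DLQ}, and critical Ashkin--Teller currents \cite{O2}. Closest to our setting, Alcalde L\'opez and Sep\'ulveda \cite{AS} decompose $\cos(\sigma\Gamma)$ into signed measures on two-valued sets for every $\sigma<1$, and obtain the case $\sigma=1/\sqrt2$ as a limit of the XOR-Ising model. All these models have a height function that is constant along the relevant boundaries. The XY model does not: because of vortices, the boundary of a hole of $A_n$ sees a mixture of the angles $\pi/2$ and $-\pi/2$.

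The expectation that level lines of the GFF govern low-temperature spin models is not new. Garban and Sep\'ulveda \cite{GS} conjectured SLE$_4$-type limits for interfaces of the Villain model, and the analogy between these clusters and level sets of the GFF underlies \cite{DF}. To our knowledge, no scaling limit of a cluster or interface of the XY model had been identified at any finite positive temperature.

Our method comes from the work of Schoug, Sep\'ulveda and Viklund \cite{SSV}. They condition $\Re\V^{i\sigma}$ on a two-valued set in order to compute its dimension. At a critical value of $\sigma$, they find that the conditional expectation becomes a positive measure on the set. We run their computation backwards, as a way of recognizing a two-valued set. Their measure also acquires a lattice meaning, which is the subject of Section~\ref{s.measure}.

\begin{thm}\label{t.measure}
In the setting of Theorem~\ref{t.main}, the measures
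\[
\mu_n=c_nn^{-2}\sum_{x\in A_n\cap D\cap n^{-1}\Z^2}\cos\theta_x\,\delta_x
\]
converge in law for the vague topology on $D$, jointly with $(\V_n,A_n)$, to
\[
\mu=\E[\Re\V\mid\F_{\A_{-a,a}}]
=a\lim_{\delta\to0+}\delta\,\crad_{D\setminus\A_{-a,a}}(z)^{-(\sigma-\delta)^2/2}\,dz .
\]
\end{thm}

\subsection{Reflections and the cosine of the field}

Here is the reason for the value $a=\pi/(2\sigma)$. Let $A$ be a subsequential limit of $A_n$, and suppose that it is a local set of $\Gamma$ with harmonic function $h_A$. Away from $A$, the computation of \cite{SSV} gives
\begin{equation}\label{e.key}
\E[\V(z)\mid\F_A]=e^{i\sigma h_A(z)}\crad_{D\setminus A}(z)^{-\sigma^2/2}.
\end{equation}
On the lattice, the reflection $\theta\mapsto\pi-\theta$ can be applied to any cluster other than $A_n$ without changing the law. So the real part of \eqref{e.key} should vanish, and $h_A$ should be an odd multiple of $a$.

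Three things must be proved. First, $A$ must be a local set, although it depends on microscopic information. Here we use that the modulus of \eqref{e.key} does not depend on the boundary values. This turns a lattice correlation inequality into an equality in the limit, and the equality case gives locality (Section~\ref{s.local}).

Second, $\V$ sees $\Gamma$ locally only modulo $4a$, so we must exclude that the angle makes a full turn along the cluster. We show that the cluster is very unlikely to enter a region where the spins point towards $-1$ (Section~\ref{s.circuits}), and deduce that $|h_A|<2a$ (Section~\ref{s.bound}). This is why $\sigma$ has to be small.

Third, reflecting other clusters must not change $h_A$. They may touch $A$ in the limit, but we show that they do so in a set of dimension less than one (Section~\ref{s.contact}), which has no harmonic measure.

\section{Preliminaries}\label{s.prelim}

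We write $Q(x,r)=x+(-r,r)^2$. The lattice version of a square is obtained by rounding its center and half-side to the lattice. Squares are always fixed before $n\to\infty$, and we suppress this rounding.

\subsection{Local sets and two-valued sets}

The GFF $\Gamma$ has covariance $G_D(z,w)\sim-\log|z-w|$ and is extended by zero outside $D$. For open $U\subset D$ we write $\Gamma=\Gamma_U+\Gamma^U$, where $\Gamma^U$ is a GFF in $U$, independent of $\Gamma_U$, and $\Gamma_U$ is harmonic in $U$. Let $\F_{U^c}$ be the sigma algebra generated by $\Gamma_U$.

Let $\zeta$ be a random variable coupled with $\Gamma$ that determines a compact set $A\subset\overline D$. We call $A$ \emph{local with data $\zeta$} if, for every open $W\subset D$ and every bounded $\Phi(\zeta)$ vanishing on $\{A\cap W\neq\emptyset\}$, the variable $\E[\Phi(\zeta)\mid\Gamma]$ is $\F_{W^c}$-measurable. In that case $\Gamma=\Gamma_A+\Gamma^A$, where $\Gamma_A$ agrees off $A$ with a harmonic function $h_A$, and $\Gamma^A$ is a GFF in $D\setminus A$ conditionally on $(\zeta,\Gamma_A)$. For $\zeta=A$ this is \cite[Lemma~3.9]{SS}, and $A$ is simply called local. The proof, by dyadic approximation of $A$ and backward martingale convergence, is the same for general $\zeta$. We write $\F_A$ for the sigma algebra generated by $(A,\Gamma_A)$.

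All our local sets are connected and contain $\partial D$, so the components of their complements are simply connected. Let $\varphi$ map $\D$ conformally onto the component containing $z$, with $\varphi(0)=z$ and $\varphi'(0)>0$. Let $\nu_\varrho$ be a smooth, rotation invariant probability measure compactly supported in $\{\varrho<|w|<1\}$. Since the Green's function is positive, every weight $p$ determined by $A$ with $|p|\le1$ satisfies
\begin{equation}\label{e.trace}
\E\big[|\Gamma^A(\varphi_*(p\,\nu_\varrho))|^2\mid A\big]\le\log(1/\varrho).
\end{equation}
In particular, $h_A(z)$ is the limit in probability of $\Gamma(\varphi_*\nu_\varrho)$ as $\varrho\to1$.

The next statement combines \cite[Proposition~1.3]{Se}, by which the set is thin, with the existence and uniqueness of two-valued sets \cite[Proposition~2]{ASW}.

\begin{prop}\label{p.unique}
Let $a\ge\pi/2$. Let $A\supset\partial D$ be a connected local set with upper Minkowski dimension less than $2$ and $h_A\in\{-a,a\}$. Then $A$ is almost surely the two-valued set $\A_{-a,a}$, which is a function of $\Gamma$.
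\end{prop}

\subsection{Imaginary chaos}

The chaos is $\V=\lim_{\eps\to0}\eps^{-\sigma^2/2}e^{i\sigma\Gamma_\eps}$, where $\Gamma_\eps$ is the circle average. We write $\V_U$ for the chaos of a GFF in a square $U$, and put $\V^+=\V$ and $\V^-=\overline\V$. For signs $q_j$,
\begin{equation}\label{e.moments}
\E\prod_{j=1}^k\V_U^{q_j}(g_j)=\int\prod_jg_j(x_j)\crad_U(x_j)^{-\sigma^2/2}\prod_{j<l}e^{-\sigma^2q_jq_lG_U(x_j,x_l)}\,dx .
\end{equation}
For a test function $g$ and $\sigma<\sqrt2$ one has $\E|\V_U(g)|^{2k}\le C^kk^{\sigma^2k/2}$, with $C$ independent of $k$, see \cite{JSW}. So $\V_U(g)$ has all exponential moments.

If $A$ is local, then \eqref{e.key} holds when tested against $g$, on the event that $A$ avoids the support of $g$. Indeed, it is exact for the regularized field once $\eps$ is smaller than the distance between these sets, as in the proof of \cite[Lemma~3.2]{SSV}.

\begin{lemma}\label{l.reconstruct}
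For every disc $B\Subset D$, the restriction $\V|_B$ determines $\Gamma|_B$ up to an additive constant in $4a\Z$. Consequently $\V$ determines $\Gamma$. For a square $U\Subset D$, the restriction $\V|_U$ determines $\Gamma^U$, and $\V|_{D\setminus\overline U}$ generates $\F_{U^c}$.
\end{lemma}
\begin{proof}
Aru and Junnila \cite{AJ} prove that the gradient of a planar Gaussian field with covariance $-\log|x-y|$ plus a smooth function is measurable with respect to its imaginary chaos, for $0<\sigma<\sqrt2$. Apply this to $\Gamma|_B$. If $g$ is a test function in $B$ of integral one, we recover $\Gamma-\Gamma(g)$ on $B$, and hence $e^{-i\sigma\Gamma(g)}\V|_B$. Since the law of $\nabla\Gamma|_B$ has no atom, $\V|_B\ne0$ almost surely. So we also recover $e^{i\sigma\Gamma(g)}$.

The other claims follow by partitions of unity. For the last one, note that a function in $H^1_0(D)$ with zero gradient on $D\setminus\overline U$ belongs to $H_0^1(U)$.
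\end{proof}

Fix once and for all a smooth radial probability density $f$ that is a positive constant on $Q(0,14)$ and vanishes outside the disc of radius $25$. Put $f_{x,r}=r^{-2}f((\cdot-x)/r)$, and define the averaged spins
\[
S(x,r)=r^{\sigma^2/2}\V(f_{x,r}),\qquad S_n(x,r)=r^{\sigma^2/2}\V_n(f_{x,r}).
\]

\begin{lemma}\label{l.small}
Let $\sigma\le1$.
\begin{enumerate}[\rm(i)]
\item For $g$ supported in a fixed compact subset of a fixed square $U$,
\[
\Big\|\V_U(g)-\int g-i\sigma\Gamma^U(g)\Big\|_{L^2(\P)}\le C\sigma^2\|g\|_\infty .
\]
\item For fixed $T>0$ and all small $\sigma$, we have $\E\exp\big(\tfrac T\sigma|\V_{Q(0,50)}(f)|\big)\le2e^{T/\sigma}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), expand in Wiener chaos. We have $\crad_U^{-\sigma^2/2}=1+O(\sigma^2)$ on the support of $g$. The terms of order at least two have squared norm at most $C\|g\|^2_\infty\iint(e^{\sigma^2G_U}-1-\sigma^2G_U)\le C\sigma^4\|g\|_\infty^2$.

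For (ii), the kernel in \eqref{e.moments} is the $\sigma^2$-th power of the kernel for $\sigma=1$. Jensen's inequality and the moment bound at $\sigma=1$ give $\|\V_{Q(0,50)}(f)\|_{L^p}\le(Cp)^{\sigma^2}$ for $p\ge1$. With $u=T/\sigma$, the expectation is therefore at most $\sum_pu^p(Cp)^{p\sigma^2}/p!$. The terms with $p\le u^2$ contribute at most $\exp(u(Cu^2)^{\sigma^2})=e^{u+o(1)}$ as $\sigma\to0$. The other terms are at most $(C'p^{\sigma^2-1/2})^p$, and their sum tends to $0$.
\end{proof}

\subsection{The XY model and its clusters}

For a finite set of vertices $\Lambda$, let $\P^{\eta,t}_\Lambda$ be the XY measure with boundary angles $\eta$ and additional weight $\exp(\sum_xt_x\cos\theta_x)$, where $t\ge0$. We omit $t$ when it is zero. By (SW) and regular variation, $\V_n\to\V_U$ in law under $\P^0_U$ for every square $U$. By rotation, $\Re\V_n\to\Im\V_U$ in law under $\P_U^{\pi/2}$.

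The inequality of Messager, Miracle-Sol\'e and Pfister \cite{MMP} gives, for all $\eta$ and $m\in\Z^\Lambda$,
\begin{equation}\label{e.mmp}
\big|\E^\eta_\Lambda[e^{im\cdot\theta}]\big|\le\E^0_\Lambda[e^{im\cdot\theta}].
\end{equation}

\begin{lemma}\label{l.exp}
For a test function $g\ge0$ in a square $U$, every exponential moment of $|\V_n(g)|$ under $\P^0_U$ is bounded in $n$. Moreover, $\E e^{u\Im\V_U(g)}\le\exp(\tfrac12u^2\Var\Im\V_U(g))$ for $u\in\R$.
\end{lemma}
\begin{proof}
By the two-component Lee--Yang theorem \cite{LS}, the XY model on a finite graph satisfies $\E\exp\sum_x(u_x\cos\theta_x+v_x\sin\theta_x)\ne0$ whenever $\Re u_x>|\Im v_x|$ for all $x$. Hence the following two symmetric variables have Laplace transforms with only imaginary zeros: $\Re\V_n(g)$ under $\P^{\pi/2}_U$, and $\Re(e^{i\alpha}\V_n(g))$ under $\P^0_U$, with $\alpha$ an independent uniform angle. In the first case the boundary acts as a real field $v$. In the second it is contracted to one vertex.

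If bounded symmetric variables $X_n$ with this property converge in law, then $\E e^{uX_n}\le e^{u^2\Var(X_n)/2}$ and $\sup_n\Var X_n<\infty$; see the proof of the weak convergence theorem in \cite{NW}. Both claims follow.
\end{proof}

Put $\xi_x=|\cos\theta_x|$. Given $\xi$, the signs of the cosines and the signs of the sines are independent Ising models. Their couplings are $\beta\xi_x\xi_y$ and $\beta(1-\xi_x^2)^{1/2}(1-\xi_y^2)^{1/2}$ respectively. The bond configuration $\omega$ is the FK representation of the first model. As usual, the field $t$ is represented by bonds to a ghost vertex of sign $+$. Given $(\xi,\omega)$, the clusters that contain no vertex of prescribed sign have independent uniform signs.

We need a conditional form of the monotonicity found in \cite{Ch,DF}. In it, the boundary angle may be $0$, or $\pi/2$, or a single random angle in $\{0,\pi\}$ that is summed over in the Gibbs measure. We allow $t_x=\infty$, which freezes $\theta_x$ at $0$.

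\begin{lemma}\label{l.fkg}
Let $\Lambda$ be a set of vertices of such a model. Condition on $\xi$ outside $\Lambda$ and on the bonds with no endpoint in $\Lambda$. The conditional law of the remaining part of $(\xi,\omega)$ is positively associated, is stochastically increasing in $t|_\Lambda$, and lies between $\P^{\pi/2,t}_\Lambda$ and $\P^{0,t}_\Lambda$.
\end{lemma}
\begin{proof}
The conditional density of $\xi|_\Lambda$ with respect to a product measure is proportional to $Z_c(\xi)Z_s(\xi)$. Here $Z_c$ is the partition function of the cosine signs, with the outside vertices identified along the given bonds, and $Z_s$ is that of all the sine signs. By Griffiths' inequalities, the mixed second derivatives of $\log Z_c$ in distinct variables among $\xi_x,t_y$ are nonnegative. The same holds for $\log Z_s$ in the variables $(1-\xi_x^2)^{1/2}$, hence also in the variables $\xi_x$. So the density satisfies the FKG lattice condition, and the law of $\xi$ increases with $t$.

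Again by Griffiths' inequalities, $\partial_{\xi_x}\log Z_c$ and $\partial_{\xi_x}\log Z_s$ are both smallest when all outside spins have angle $\pi/2$, and both largest when they have angle $0$. This gives the comparison for $\xi$. Finally, given $\xi$, the bonds follow an FK measure, which is associated and increases with $\xi$, with $t$ and with the wiring.
\end{proof}

From now on we assume (SW) and pass to a subsequence along which $(\V_n,A_n,\mu_n)$ converges in law to some $(\V,A,\mu)$. The measures $\mu_n$ are tight because they are positive and $\E\mu_n(g)=\E\Re\V_n(g)$. The set $A$ is connected and contains $\partial D$. We let $\Gamma$ be the GFF determined by $\V$. Further subsequences are taken whenever needed.

\section{Imaginary chaos conditioned on the cluster}\label{s.local}

We first show that microscopic information outside a square says nothing about the limiting field inside it, beyond the macroscopic boundary values.

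\begin{lemma}\label{l.markov}
Let $U\Subset D$ be a square. Let $Y_n$ be a real function of the spins outside $U$ and of the bonds with no endpoint in $U$. If $(\V_n,Y_n)\to(\V,Y)$ in law, then $\Gamma^U$ is independent of $(Y,\Gamma_U)$.
\end{lemma}
\begin{proof}
Let $\G$ be generated by $Y$ and $\V|_{D\setminus\overline U}$, so that $\G\supset\F_{U^c}$ by Lemma~\ref{l.reconstruct}. Take test functions $g_1,\dots,g_k\ge0$ supported in a compact convex set $K\subset U$. Let $M=\prod_j\V^{q_j}(g_j)$, and let $c(g)$ be the right-hand side of \eqref{e.moments}.

By \eqref{e.mmp}, the conditional expectation of the lattice version of $M$, given the configuration outside $U$, is bounded in modulus by its expectation under $\P_U^0$. The latter tends to $c(g)$ by Lemma~\ref{l.exp}. Testing against bounded continuous functions of $Y_n$ and $\V_n|_{D\setminus\overline U}$, we get
\[
|\E[M\mid\G]|\le c(g).
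\]

On the other hand, $\E[M\mid\F_{U^c}]$ is the integral in \eqref{e.moments} with the extra factor $\exp(i\sigma\sum_jq_j\Gamma_U(x_j))$. If every $g_j$ has support of diameter at most $\eps$, its modulus is at least $c(g)(1-k\sigma\eps\sup_K|\nabla\Gamma_U|)$. In that case
\[
\big\|\E[M\mid\G]-\E[M\mid\F_{U^c}]\big\|_2^2
=\big\|\E[M\mid\G]\big\|_2^2-\big\|\E[M\mid\F_{U^c}]\big\|_2^2\le C_{k,K}\,\eps\,c(g)^2 .
\]
For general $g_j$, use a partition of unity of mesh $\eps$. The numbers $c(\cdot)$ of the pieces are nonnegative and add up to $c(g)$. So the triangle inequality gives the same bound for every $\eps$, and $\E[M\mid\G]=\E[M\mid\F_{U^c}]$.

The chaos has exponential moments, so $\V|_U$ has the same conditional law given $\G$ as given $\F_{U^c}$. Since it determines $\Gamma^U$, the lemma follows.
\end{proof}

We also need partial explorations. Fix $z\in D$. For a continuum $K$ with $\partial D\subset K\subset\overline D$, put $\tau(K)=\log(\crad_D(z)/\crad_{D\setminus K}(z))\in[0,\infty]$. Grow $A_n$ from $\partial D$ by a deterministic rule, testing one adjacent edge at a time. Let $A_n^t$ be the first set obtained with $\tau\ge t$, or $A_n$ if there is none. Take joint limits $A^t$ for rational $t\ge0$.

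By Carath\'eodory's kernel theorem, $K\mapsto\crad_{D\setminus K}(z)$ is continuous for the Hausdorff distance, and hence uniformly continuous. Therefore the sets $A^t\subset A$ increase from $A^0=\partial D$, and
\begin{equation}\label{e.clock}
\tau(A^t)=\tau(A)\wedge t,\qquad A^t=A\quad\text{on }\{\tau(A)<t\}.
\end{equation}

\begin{prop}\label{p.local}
The set $A$ is local with data $(A,\mu)$. The set $A^t$ is local with data $(A^s)_{s\le t}$.
\end{prop}
\begin{proof}
Let $B$ be one of these sets, $\zeta$ its data, and $\zeta_n$ the lattice data. Suppose that $\Phi$ is bounded and continuous, and vanishes when $B$ is within some fixed positive distance of a square $U\Subset D$. For large $n$, the variable $Y_n=\Phi(\zeta_n)$ is as in Lemma~\ref{l.markov}: to compute it, run the exploration and return $0$ if it approaches $U$. Hence $\E[\Phi(\zeta)\mid\Gamma]$ is $\F_{U^c}$-measurable. By a monotone class argument, this holds for all bounded $\Phi$ vanishing on $\{B\cap\overline U\ne\emptyset\}$.

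If $\Phi$ vanishes on $\{B\cap W\neq\emptyset\}$, the conclusion holds for all squares $U\Subset W$. The spaces $H_0^1(U)$ span a dense subspace of $H^1_0(W)$. So, by the Wiener chaos expansion, the intersection of these $\F_{U^c}$ is $\F_{W^c}$.
\end{proof}

\section{Circuit and arm estimates}

This section contains the percolation estimates. A \emph{circuit at $(x,r)$} is an open circuit in $Q(x,3r)\setminus Q(x,r)$ surrounding $Q(x,r)$. We use the theorem of K\"ohler-Schindler and Tassion \cite[Theorem~1]{KT}. It provides a universal increasing homeomorphism $\psi$ of $[0,1]$ such that
\begin{equation}\label{e.rsw}
p_{\rm long}\ge\psi(p_{\rm short})
\end{equation}
for every positively associated bond percolation that is invariant under the symmetries of $\Z^2$. Here $p_{\rm long}$ and $p_{\rm short}$ are the probabilities of crossing a $6m\times2m$ rectangle in the long and in the short direction.

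\subsection{Circuit estimate}\label{s.circuits}

\begin{lemma}\label{l.circuit}
For every $\eps>0$ there are $T,\sigma_1>0$, depending only on $\eps$, such that the following holds if $\sigma\le\sigma_1$. Consider the model in $Q(x,50r)$ with boundary angle $\pi/2$ and weight $\exp(\frac T\sigma\Re S_n(x,r))$. For $n$ large, with probability at least $1-\eps$ there is a circuit at $(x,r)$ connected to the ghost.
\end{lemma}
\begin{proof}
By scaling, take $x=0$ and $r=1$.

\emph{Step 1: a radial crossing.} Fix nonzero test functions $g_0\ge0$ supported in $Q(0,\frac12)$, and $0\le g\le f$ supported in $Q(0,\frac92)\setminus Q(0,\frac72)$. Consider the model in $U=Q(0,5)$ with boundary angle $\pi/2$ and weight $\exp(\frac T\sigma\Re\V_n(g))$. If $Q(0,\frac12)$ is not connected to the ghost, then $\Re\V_n(g_0)$ is symmetric given $(\xi,\omega)$. This event therefore has probability at most twice that of $\{\Re\V_n(g_0)\le0\}$.

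Let $n\to\infty$ and then $\sigma\to0$. By Lemma~\ref{l.small}(i), $\sigma^{-1}\Im\V_U\to\Gamma^U$ in $L^2(\P)$ on test functions. By Lemma~\ref{l.exp}, the weights are uniformly integrable in both limits. The Cameron--Martin formula then bounds the limiting probability by
\[
2\,\P\Big(\Gamma^U(g_0)+T\iint g_0\,G_U\,g\le0\Big).
\]
For $T$ large, this is smaller than any prescribed $\eps'>0$.

\emph{Step 2: an invariant model.} Let $t$ be the constant value that the field in the statement takes on $Q(0,14)$. We realize the measures $\P^{\pi/2,t}_\Lambda$ simultaneously by coupling from the past, in the spirit of \cite{HS}.

Give every vertex two independent rate-one Poisson processes on $(-\infty,0)$, called up and down, whose points carry uniform labels. At a point attached to $y$, compute the quantile, at that label, of the conditional law of $\xi_y$ in $\Lambda$ given the other current values. Replace $\xi_y$ by its maximum with this quantile at an up point, and by its minimum with it at a down point. The two moves together generate the heat-bath dynamics, which is ergodic because the conditional densities are bounded above and below.

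By Lemma~\ref{l.fkg}, each move is increasing in the current state and in $\Lambda$. Start from $\xi=0$ at time $-s$ and let $s\to\infty$. The state at time $0$ increases to a sample $\xi^\Lambda$. Given $\xi^\Lambda$, construct $\omega^\Lambda$ in the same way from independent processes attached to the bonds. Then $\omega^\Lambda$ increases with $\Lambda$ and with the set of up points, and decreases with the set of down points.

For an edge $e$, let $\Lambda(e)$ be the set of vertices within sup-distance $10$ of its midpoint, and put $\omega^*(e)=\omega^{\Lambda(e)}(e)$. This percolation is invariant under the lattice symmetries. It is positively associated by the Harris--FKG inequality for Poisson processes \cite[Theorem~20.4]{LP}. On $Q(0,4)$ we have
\begin{equation}\label{e.sandwich}
\omega^{Q(0,5)}\le\omega^*\le\omega^{Q(0,14)}.
\end{equation}

\emph{Step 3: circuits.} By Step~1 and monotonicity in the field, with probability at least $1-\eps'$ the configuration $\omega^{Q(0,5)}$ has a path crossing $Q(0,3)\setminus Q(0,1)$ that is connected to the ghost. Such a path excludes a dual circuit of $\omega^*$ in this annulus.

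The annulus is the union of four $6\times2$ rectangles. By association, the dual of $\omega^*$ has $p_{\rm long}^4\le\eps'$, so $p_{\rm short}\le\psi^{-1}(\eps'^{1/4})$ by \eqref{e.rsw}. If none of the four rectangles has a short dual crossing, then $\omega^*$ has a circuit at $(0,1)$, and this circuit meets the path above. By \eqref{e.sandwich}, $\omega^{Q(0,14)}$ has the required circuit with probability at least $1-\eps'-4\psi^{-1}(\eps'^{1/4})$. The model in the statement dominates $\omega^{Q(0,14)}$, so it suffices to take $\eps'$ small.
\end{proof}

When $\sigma$ is small, the weight in Lemma~\ref{l.circuit} is nearly constant on configurations that already point in the direction of the field. This lets us remove it.

\begin{prop}\label{p.block}
For every $\eps>0$ there is $\sigma_2>0$ such that the following holds if $\sigma\le\sigma_2$. If the squares $Q(x_j,50r_j)\Subset D$, $1\le j\le N$, have disjoint closures, then
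\[
\P\big(A\cap Q(x_j,r_j)\ne\emptyset\text{ and }\Re S(x_j,r_j)<-1+\sigma^{3/2}\text{ for all }j\big)\le2\eps^N .
\]
\end{prop}
\begin{proof}
The event is open, so it is enough to bound its lattice version for large $n$. Take $T$ from Lemma~\ref{l.circuit} for $\eps/3$. Set $u=T/\sigma$ and $X=\sum_j\Re S_n(x_j,r_j)$. Let $\P^\pm$ be the model whose boundary angle is uniform in $\{0,\pi\}$, and let $\widetilde\P$ be $\P^\pm$ weighted by $e^{uX}$. Let $E$ be the event that the boundary angle is $\pi$ and that $A_n$ meets every $Q(x_j,r_j)$. Reflecting all spins by $\theta\mapsto\pi-\theta$, we see that the probability in question is at most
\[
2\,\P^\pm\big(E,\ X>N(1-\sigma^{3/2})\big)\le2e^{-uN(1-\sigma^{3/2})}\,\E^\pm[e^{uX}]\,\widetilde\P(E).
\]

Condition on the spins outside the large squares, expand the exponential, and apply \eqref{e.mmp} term by term. With Lemmas~\ref{l.exp} and \ref{l.small}(ii), this gives $\limsup_n\E^\pm[e^{uX}]\le(2e^u)^N$.

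On $E$, any circuit at $(x_j,r_j)$ belongs to the boundary cluster. That cluster has sign $-$, so the circuit is not connected to the ghost. Applying Lemmas~\ref{l.fkg} and \ref{l.circuit} in one square after another gives $\widetilde\P(E)\le(\eps/3)^N$. Since $u\sigma^{3/2}\to0$ as $\sigma\to0$, the result follows.
\end{proof}

\subsection{One-arm estimate}

In the rest of this section $\sigma$ is small enough for Lemma~\ref{l.circuit} with $\eps=1/2$, and constants may depend on $\beta$.

\begin{lemma}\label{l.arm}
There are $c,C>0$ and $\kappa\in(0,1)$ such that, for fixed $x,r$ and large $n$,
\begin{gather}
\P^{\pi/2}_{Q(x,50r)}\big(\text{there is a circuit at }(x,r)\big)\ge c,\label{e.circ}\\
\P\big(A_n\cap Q(x,r)\neq\emptyset\big)\le C\big(r/\dist(x,\partial D)\big)^\kappa\qquad(x\in D).\label{e.arm}
\end{gather}
In particular, $A$ has upper Minkowski dimension at most $2-\kappa$.
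\end{lemma}
\begin{proof}
The weight in Lemma~\ref{l.circuit} has mean at least one and a bounded second moment. So \eqref{e.circ} follows from the Cauchy--Schwarz inequality.

By Lemma~\ref{l.fkg}, under $\P^0_{Q(x,50r)}$ there is a circuit of sign $+$ with probability at least $c/2$. Let $v$ equal $\pi$ on $Q(x,4r)$, vanish outside $Q(x,5r)$, and have Lipschitz constant $C/r$. Replacing $\theta$ by $\theta+v$ reverses the signs in $Q(x,4r)$ and preserves the conditional law of the bonds there. Since $\E\sin(\theta_y-\theta_{y'})=0$, the relative entropy of the law of $\theta+v$ with respect to that of $\theta$ is
\[
\beta\sum_{y\sim y'}\E[\cos(\theta_y-\theta_{y'})]\,\big(1-\cos(v_y-v_{y'})\big)\le C .
\]
By the entropy inequality, a circuit of sign $-$ has probability at least some $c'>0$. Such a circuit separates $Q(x,r)$ from the boundary cluster. Applying the upper bound of Lemma~\ref{l.fkg} in disjoint concentric annuli, from the outside in, gives \eqref{e.arm}.

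Summing \eqref{e.arm}, we find that the expected number of dyadic squares of side $r$ that meet $A$ is $O(r^{\kappa-2})$. The last claim follows from the Borel--Cantelli lemma.
\end{proof}

\subsection{Contact with other clusters}\label{s.contact}

Fix a closed square $\Sigma\subset D$. Let $F_n$ be the union of $\Sigma$ and the clusters with a vertex in $\Sigma$, intersected with $\overline D$, and let $F$ be a joint limit. The next proof adapts the pivotal estimate of Aizenman, Kesten and Newman \cite{AKN}, in the multi-scale form due to Garban \cite{Ga}.

\begin{prop}\label{p.contact}
On the event $\{A\cap\Sigma=\emptyset\}$, the set $A\cap F$ has Hausdorff dimension at most $1-\kappa/2$ almost surely.
\end{prop}
\begin{proof}
Let $E$ be the event that $A_n$ has a vertex in $\Sigma$. Call $x\in r\Z^2$ \emph{pivotal} if $E$ fails, $Q(x,4r)\cap\Sigma=\emptyset$, and both $A_n$ and $F_n$ have a vertex in $Q(x,r)$. In that case, opening any circuit at $(x,r)$ makes $E$ occur. This is also true near $\partial D$, since the edges outside $D$ are open.

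Tile the plane by blocks $Q(x,51r)$, with $x$ in one of the finitely many cosets of $102r\Z^2$ in $r\Z^2$. Start with the exterior of $D$ revealed. As long as the known part of the boundary cluster has an unrevealed neighbor, reveal the block of such a neighbor. This means revealing $\xi$ in the block and all bonds between revealed vertices. Let $x_1,\dots,x_J$ be the centers of the revealed blocks, and let $\G_j$ be the information after $j$ steps. Every pivotal point of the coset is among the $x_j$. By \eqref{e.arm}, $\E J\le Cr^{\kappa-2}$ for large $n$.

Let $C_j$ be the event that there is a circuit at $(x_j,r)$. Put $Z_j=\one_{C_j}-\P(C_j\mid\G_{j-1})$ for $j\le J$, and $Z_j=0$ otherwise. These are martingale differences bounded by one, so
\[
\E\Big[\one_E\sum_jZ_j\Big]\le(\E J)^{1/2}.
\]

By Lemma~\ref{l.fkg} and \eqref{e.circ}, $\P(C_j\mid\G_{j-1})\ge c$. Here vertices outside $D$ are regarded as having an infinite field. By association, conditioning further on $C_j$ increases the law of $\omega$ stochastically. In a monotone coupling of the two laws, $E$ holds in the larger configuration whenever $x_j$ is pivotal in the smaller one. Thus, on $\{j\le J\}$,
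\begin{align*}
\E[\one_EZ_j\mid\G_{j-1}]
&=\P(C_j\mid\G_{j-1})\big(\P(E\mid C_j,\G_{j-1})-\P(E\mid\G_{j-1})\big)\\
&\ge c\,\P(x_j\text{ is pivotal}\mid\G_{j-1}).
\end{align*}
Summing over $j$ and over the cosets, the expected number of pivotal points is at most $Cr^{-1+\kappa/2}$.

Now let $N_r$ count the $x\in r\Z^2$ for which $Q(x,r)$ meets $A\cap F$ and $Q(x,4r)\cap\Sigma=\emptyset$. By Fatou's lemma, $\E[N_r;A\cap\Sigma=\emptyset]\le Cr^{-1+\kappa/2}$. On $\{A\cap\Sigma=\emptyset\}$ these squares cover $A\cap F$ for all small $r$, which proves the claim.
\end{proof}

\section{Identification of the limit}\label{s.ident}

\subsection{Bound on the harmonic function}\label{s.bound}

We first show that the harmonic function stays away from the levels at which the spins point towards $-1$.

\begin{prop}\label{p.window}
There is a universal $\sigma_0$ such that the following holds if $\sigma\le\sigma_0$. Let $B$ be a connected local set with $\partial D\subset B\subset A$. Then, almost surely,
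\[
\dist\big(h_B(w),\,2a+4a\Z\big)\ge1\qquad\text{for all }w\in D\setminus B.
\]
\end{prop}
\begin{proof}
We show that a violation produces arbitrarily many disjoint unlikely events, at a bounded combinatorial cost for each. The bookkeeping with binary trees is a standard device in dependent percolation, see e.g.\ \cite{Ra}. In this proof distances are in the sup norm, $C$ denotes universal constants, and $\widehat B=B\cup(\C\setminus D)$.

\emph{Step 1: a path.} Suppose that $|h_B-b|<1$ somewhere, with $b\in2a+4a\Z$, and let $\Omega$ be a component of this open set. Then $\overline\Omega$ meets $B$. Otherwise $h_B$ would equal one of the constants $b\pm1$ on the outer boundary of $\Omega$, and hence throughout $\Omega$, since the components of $D\setminus B$ are simply connected.

Let $r_k=100^{-k}$. It is therefore enough to prove, for each $k_0$, that the following event $\mathcal E\in\F_B$ has probability zero. For every $m\ge1$ there is a polygonal path $\ell\subset D\setminus B$ with rational vertices such that:
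\begin{itemize}
\item $\dist(h_B,2a+4a\Z)<1$ along $\ell$;
\item $\ell$ has diameter at least $50r_{k_0}$;
\item $\ell$ contains a point $p$ within distance $r_{k_0+m}/4$ of $B$.
\end{itemize}
Fix $m$. On $\mathcal E$ we choose $\ell$, and make all the choices below, in an $\F_B$-measurable way.

\emph{Step 2: a forest.} A \emph{cell} is a pair $v=(x,k)$ with $x\in r_k\Z^2$. Its annulus is $R_v=Q(x,20r_k)\setminus\overline{Q(x,2r_k)}$. The cell is \emph{alive} if $Q(x,r_k)$ meets both $\ell$ and $\widehat B$. In that case both sets cross $R_v$. An alive cell is a \emph{leaf} if there is $w_v\in\ell$ with
\[
5r_k\le|w_v-x|_\infty\le10r_k,\qquad\dist(w_v,\widehat B)\ge r_{k+1}/4 .
\]
If it is not a leaf, choose points of $\ell$ on $\partial Q(x,5r_k)$ and on $\partial Q(x,10r_k)$. The nearest points of $r_{k+1}\Z^2$ define two alive cells, the children of $v$. Their squares $Q(\cdot,20r_{k+1})$ are disjoint and lie in $R_v$.

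As roots, take the $m$ alive cells nearest to $p$ at levels $k_0,\dots,k_0+m-1$. Their annuli are disjoint. Since $\ell$ is at positive distance from $B$, the roots generate a finite forest. It has $N\ge m$ leaves and fewer than $2N$ cells, and the leaves have disjoint annuli.

For a leaf $v=(x,k)$, put $\rho_v=10^{-5}r_k$. Choose $y_v\in\rho_v\Z^2$ within $\rho_v/2$ of a point of $\widehat B\cap\partial Q(x,7r_k)$. Then $U_v=Q(y_v,50\rho_v)\Subset R_v$.

Each root has boundedly many possible positions given the previous root. The same is true of each child given its parent, and of each $y_v$ given $v$. So the collection $(v,y_v)_{v\text{ leaf}}$ belongs to a deterministic family $\mathcal T_N$ of collections of $N$ cells with disjoint annuli, and
\begin{equation}\label{e.count}
|\mathcal T_N|\le C_{k_0}C^N .
\end{equation}

\emph{Step 3: every leaf is exceptional.} For $v=(x,k)$, let $\|\Gamma\|_v$ be the supremum of $|\Gamma(g)|$ over $g\in C_c^\infty(R_v)$ with $\int g=0$ and $|\nabla^jg|\le r_k^{-2-j}$ for $j\le2$. Fix a large constant $K$, and drop the index $v$ from $w,y,\rho,U$. We claim that, if $\sigma$ is small in terms of $K$, every leaf satisfies one of the following:
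\begin{enumerate}[(a)]
\item $|\Gamma^B(f_{w,\rho})|>K$;
\item $\|\Gamma\|_v>K$;
\item $\|\Gamma\|_v\le K$, $U\Subset D$, and $|S(y,\rho)-e^{i\sigma\Gamma(f_{y,\rho})}|>\sigma^{3/2}/2$;
\item $U\Subset D$, $A\cap Q(y,\rho)\ne\emptyset$, and $\Re S(y,\rho)<-1+\sigma^{3/2}$.
\end{enumerate}

Suppose that (a) and (b) fail. The support of $f_{w,\rho}$ avoids $\widehat B$, so $\Gamma(f_{w,\rho})=h_B(w)+\Gamma^B(f_{w,\rho})$. It follows that $\Gamma(f_{w',\rho})$ is within $CK$ of $2a+4a\Z$ whenever $4r_k\le|w'-x|_\infty\le11r_k$. If $U$ were not compactly contained in $D$, one of these test functions would be supported outside $D$. Its average would then be $0$, which is impossible when $2a>CK$. So $U\Subset D$, and $Q(y,\rho)$ meets $B\subset A$. If (c) also fails, then $\Re S(y,\rho)\le-1+CK^2\sigma^2+\sigma^{3/2}/2$, and (d) holds.

\emph{Step 4: probabilities.} Let $\eps>0$. We claim that for $K$ large and then $\sigma$ small, any $j$ given cells of an element of $\mathcal T_N$ all satisfy (b) with probability at most $2\eps^j$, and likewise for (c) and for (d). For (d), this is Proposition~\ref{p.block}.

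For (b), take functions $g_v$ of mean zero supported in the disjoint annuli. Then
\begin{align*}
\Var\Gamma\Big(\sum_vg_v\Big)
&=\sup_{u\in H_0^1(D)}\Big[2\sum_v\int g_vu-\frac1{2\pi}\int|\nabla u|^2\Big]\\
&\le\sum_v\sup_{u\in H^1(R_v)}\Big[2\int g_vu-\frac1{2\pi}\int_{R_v}|\nabla u|^2\Big].
\end{align*}
Thus, modulo constants, independent Neumann free fields in the annuli can be obtained by adding an independent centered Gaussian field to the restrictions of $\Gamma$. By Jensen's inequality, scale invariance and Fernique's theorem, $\E\exp\sum_v\|\Gamma\|_v\le C^j$. So the probability is at most $(Ce^{-K})^j$.

For (c), write $\Gamma=\Gamma_U+\Gamma^U$ in each $U=U_v$. Let $H$ be the supremum of $|\Gamma^U(f_{w',\rho/2})|$ over $w'$ in the support of $f_{y,\rho}$. It is finite, and its law is universal. By the mean value property, if $H\le K$ and $\|\Gamma\|_v\le K$, then $\widetilde h=\Gamma_U-\Gamma_U(f_{y,\rho})$ is bounded by $CK$ on this support. Moreover,
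\[
\big|S(y,\rho)-e^{i\sigma\Gamma(f_{y,\rho})}\big|
=\big|\rho^{\sigma^2/2}\V_U(f_{y,\rho}e^{i\sigma\widetilde h})-e^{i\sigma\Gamma^U(f_{y,\rho})}\big| .
\]
Condition on the field outside all the squares $U_v$, which makes the fields $\Gamma^{U_v}$ independent. Suppose that $|\widetilde h|\le CK$ on the support. Since $\int f_{y,\rho}\widetilde h=0$, Lemma~\ref{l.small}(i) shows that both terms on the right equal $1+i\sigma\Gamma^U(f_{y,\rho})$ up to an error $C_K\sigma^2$ in $L^2$. Hence the events (c) are contained in conditionally independent events of probability at most $\P(H>K)+C_K\sigma$. This proves the claim.

\emph{Step 5: conclusion.} Choose a universal $\eps$ so small that $\sum_N|\mathcal T_N|2^N\eps^{N/4}<\infty$, using \eqref{e.count}. By the Borel--Cantelli lemma, almost surely for all large $N$, every element of $\mathcal T_N$ has fewer than $N/4$ cells of each of the types (b), (c), (d). Therefore, almost surely on $\mathcal E$ and for all large $m$, more than a quarter of the leaves satisfy (a).

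But the forest is $\F_B$-measurable. Given $\F_B$, each $\Gamma^B(f_{w,\rho})$ has variance at most $C$, because $\dist(w,B)\le C\rho$. By Markov's inequality, the conditional probability that more than a quarter of the leaves satisfy (a) is at most $4C/K^2\le1/2$. Letting $m\to\infty$ gives $\P(\mathcal E)\le\P(\mathcal E)/2$.
\end{proof}

\begin{cor}\label{c.bound}
Almost surely, $|h_A|\le2a-1$ on $D\setminus A$.
\end{cor}
\begin{proof}
Fix $z$, and write $h_t=h_{A^t}(z)$ and $\tau_t=\tau(A^t)$ for the exploration of Section~\ref{s.local}. Let $s<t$ be rational. By \eqref{e.trace} and $G_{D\setminus A^t}\le G_{D\setminus A^s}$, the variable $h_s$ is determined by $A^s$ and $\Gamma_{A^t}$.

For small deterministic $\eps$, given $\F_{A^s}$, the circle average $\Gamma_\eps(z)$ is Gaussian with mean $h_s$ and variance $\log(\crad_D(z)/\eps)-\tau_s$. The same holds with $t$ in place of $s$, given $(A^u)_{u\le t}$ and $\Gamma_{A^t}$. Computing the mean of $\exp(b(\Gamma_\eps(z)-h_s)+b^2\tau_s/2)$ in these two ways yields
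\[
\E\exp\big(b(h_t-h_s)-\tfrac12b^2(\tau_t-\tau_s)\big)=1,\qquad b\in\R .
\]
With \eqref{e.clock}, this gives $\P(|h_t-h_s|\ge1)\le2e^{-1/(2(t-s))}$.

So, with probability tending to one as $k\to\infty$, the sequence $(h_{jt/k})_{0\le j\le k}$ has all its steps smaller than $1$. It starts at $0$, and by Proposition~\ref{p.window} it avoids the intervals $\pm(2a-1,2a+1)$. Hence $|h_t|\le2a-1$. If $z\notin A$, then $A^t=A$ for large $t$. Letting $z$ range over a countable dense set completes the proof.
\end{proof}

\subsection{The two values}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Fix a closed square $\Sigma\subset D$. If $A_n$ has no vertex in $\Sigma$, define $\theta'$ by applying $\theta\mapsto\pi-\theta$ to all clusters with a vertex in $\Sigma$. Otherwise put $\theta'=\theta$. Then $(\theta',\omega)$ has the same law as $(\theta,\omega)$. Take a joint limit $(\V,\V',A,F)$, with $F$ as in Section~\ref{s.contact}. Let $\Gamma'$ be the GFF determined by $\V'$, and $h'_A$ its harmonic function. The pairs $(\Gamma,A)$ and $(\Gamma',A)$ have the same law. On the event $E_\Sigma=\{A\cap\Sigma=\emptyset\}$,
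\begin{equation}\label{e.flip}
\V'=-\overline\V\ \text{ in the interior of }\Sigma,\qquad\V'=\V\ \text{ in }D\setminus F .
\end{equation}

We claim that on $E_\Sigma$ we have $h_A'=h_A$ in the component $O$ of $D\setminus A$ containing $\Sigma$. Let $\varphi:\D\to O$ be the conformal map normalized at the center of $\Sigma$, and let $u=(h_A'-h_A)\circ\varphi$. By Corollary~\ref{c.bound}, $|u|\le4a-2$. So both $u$ and $\varphi$ have radial limits $u^*$ and $\varphi^*$ almost everywhere.

Let $B\subset\C$ be a rational disc, and let $\chi$ be smooth, positive in $B$ and zero elsewhere. Work on the event $E_\Sigma\cap\{\overline B\cap F=\emptyset\}$. By \eqref{e.flip} and Lemma~\ref{l.reconstruct}, $\Gamma'-\Gamma$ equals a constant $c_B\in4a\Z$ in a neighborhood of $\overline B\cap D$ in $D$. For $k\in\Z$, put $p(w)=(w/|w|)^k\chi(\varphi(w))$. Then
\[
\int(u-c_B)\,p\,d\nu_\varrho=\big(\Gamma^A-\Gamma'^A\big)\big(\varphi_*(p\,\nu_\varrho)\big).
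\]
By \eqref{e.trace}, the right-hand side tends to $0$ in probability as $\varrho\to1$. Thus all Fourier coefficients of $(u^*-c_B)\,\chi\circ\varphi^*$ vanish, and $u^*=c_B$ almost everywhere on $\{\varphi^*\in B\}$. Since $|u^*|<4a$, this means that $u^*=0$ there.

Varying $B$, we find that $u^*=0$ almost everywhere on $\{\varphi^*\notin F\}$. By Makarov's theorem \cite{Ma}, a set of dimension less than one has zero harmonic measure in any simply connected domain. Since $\varphi^*$ takes values in $A$, Proposition~\ref{p.contact} shows that $\{\varphi^*\in F\}$ is a null set. Hence $u=0$, as claimed.

Now let $g$ be a real test function supported in the interior of $\Sigma$. By \eqref{e.key},
\[
\Phi:=\one_{E_\Sigma}\,\E[\Re\V(g)\mid\F_A]=\one_{E_\Sigma}\int g(z)\cos(\sigma h_A(z))\crad_{D\setminus A}(z)^{-\sigma^2/2}\,dz .
\]
By the claim, $\Phi$ is unchanged when $\Gamma$ is replaced by $\Gamma'$. Using the equality in law and then \eqref{e.flip}, we get
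\[
\E[\Phi^2]=\E[\Phi\,\Re\V(g)]=\E[\Phi\,\Re\V'(g)]=-\E[\Phi\,\Re\V(g)].
\]
So $\Phi=0$. Varying $\Sigma$ and $g$ over countable families gives $\cos(\sigma h_A)=0$ on $D\setminus A$. Together with Corollary~\ref{c.bound}, this shows that $h_A\in\{-a,a\}$.

By Proposition~\ref{p.local} and Lemma~\ref{l.arm}, the set $A$ satisfies the assumptions of Proposition~\ref{p.unique}. Hence $A=\A_{-a,a}$. All subsequential limits agree, and the theorem follows.
\end{proof}

\section{Remarks on the magnetization of the cluster}\label{s.measure}

The critical charge attached in \cite{SSV} to $\A_{-a,a}$ is $\pi/(2a)$. For our value of $a$, this is precisely the charge $\sigma$ of the spin field. The second equality in Theorem~\ref{t.measure} is therefore the identity obtained in the proof of \cite[Proposition~6.1]{SSV}, transported to $D$ by a conformal map. It remains to prove the first.

\begin{proof}[Proof of Theorem~\ref{t.measure}]
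Define $\theta''$ by reflecting all spins outside the boundary cluster, and take a joint limit $(\V,\V'',A,\mu)$. The pair $(\Gamma'',A)$ has the same law as $(\Gamma,A)$, and
\[
2\mu=\Re\V+\Re\V'',\qquad\V''=-\overline\V\ \text{ in }D\setminus A .
\]
The field $-\overline\V$ is the chaos of $2a-\Gamma$, whose law on a disc $B\Subset D$ is equivalent to that of $\Gamma$. By Lemma~\ref{l.reconstruct}, $\Gamma''+\Gamma$ is constant in each component of $D\setminus A$, with value in $2a+4a\Z$. By \eqref{e.trace}, this value is $h_A''+h_A$. Both terms are $\pm a$, so $h_A''=h_A$ and $\Gamma''^A=-\Gamma^A$. As $A$ is thin, $\Gamma=h_A+\Gamma^A$ and $\Gamma''=h_A-\Gamma^A$.

It follows that $\mu$ is a function of $\Gamma$. By Proposition~\ref{p.local}, it is also conditionally independent of $\Gamma$ given $\F_A$. So it is $\F_A$-measurable. Finally, $\Gamma$ and $\Gamma''$ have the same conditional law given $\F_A$, whence
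\[
\mu=\tfrac12\E[\Re\V+\Re\V''\mid\F_A]=\E[\Re\V\mid\F_A].\qedhere
\]
\end{proof}

We close by noting the limits of these results. They concern the boundary cluster as a compact set and as a measure. We have not treated the other clusters, nor the convergence of boundaries as parametrized curves. We expect both theorems to hold in the whole Berezinskii--Kosterlitz--Thouless phase. At the critical point, where $\sigma=1/2$, the limit would then be the CLE$_4$ carpet. Our proof needs small $\sigma$ in Lemma~\ref{l.circuit} and in Propositions~\ref{p.block} and~\ref{p.window}.

\end{document}
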